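\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Hd}{\overline{\mathcal{H}}_d}
\newcommand{\degto}{\rightsquigarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Def}{Def}

\title[T-singularities on stable limits of surfaces in $\PP^3$]{T-singularities and boundary divisors for\\ stable limits of surfaces in $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a given finite collection of T-singularities occurs on a Koll\'ar--Shepherd-Barron--Alexeev stable limit of smooth surfaces of sufficiently large degree $d$ in $\PP^3$ if and only if $d-4$ is prime to all of their indices. In particular, every Wahl singularity appears along a boundary divisor of the moduli space of these surfaces, in all large degrees that the divisibility of the canonical class allows. The proof uses equivariant degenerations of Danielewski surfaces. We also show that each Wahl singularity of index prime to $3$ is the only non Du Val singularity on the general member of such a divisor, in explicit degrees.
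\end{abstract}

\maketitle

\section{Introduction}

For $d\ge5$, let $\Hd$ be the closure of the locus of smooth complex surfaces of degree $d$ in $\PP^3$ inside the KSBA moduli space of stable surfaces \cite{KSB,Ale}. We call the surfaces it parametrizes \emph{stable limits of degree $d$}. Its \emph{boundary} is the locus of surfaces with a non Du Val singularity. Two basic questions about $\Hd$ are which singularities occur, and what the divisors in the boundary are; see \cite{Hac}.

A log terminal point of a stable limit is a \emph{T-singularity} \cite{KSB}. That is, it is either Du Val or of the form
\begin{equation}\label{T}
\tfrac{1}{kn^2}(1,kna-1)=(xy=z^{kn})\subset\tfrac1n(1,-1,a),\qquad n\ge2,\quad \gcd(a,n)=1 .
\end{equation}
Its \emph{index} is $1$ in the first case and $n$ in the second. The singularities \eqref{T} with $k=1$ are the \emph{Wahl singularities} \cite{Wahl}. They have a single $\QQ$-Gorenstein deformation parameter, and so they link the two questions.

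Rana \cite{Rana} described the divisor of stable quintic surfaces with one $\frac14(1,1)$ singularity, and DeVleming \cite{DeV} found such a divisor in every odd degree. Chen, Lee and Soo \cite{CLS} studied the divisors that come from canonical degenerations of $\PP^3$; their general members are again smooth or have one $\frac14(1,1)$ point. For other T-singularities, most of the work has gone into restrictions. The bound of \cite{Rana} led to bounds on the length of the singularity that are linear in $K^2$, due to Rana and Urz\'ua \cite{RU} and to Evans and Smith \cite{ES}. Such bounds do not say which singularities exist, and in some classical families very few do. The log terminal degenerations of $\PP^2$ have only Wahl singularities of Markov type \cite{HP}. For limits of Horikawa surfaces with $K^2=2p_g-4\ge16$ having only T-singularities, there is a single non Du Val type for each $p_g$ \cite{MNU}.

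We show that surfaces in $\PP^3$ behave in the opposite way. In large degree, the only restriction is that the canonical class is divisible by $d-4$.

\begin{Theorem}\label{main}
Let $p_1,\dots,p_r$ be T-singularities, not necessarily distinct, of indices $n_1,\dots,n_r$. There is an integer $d_0$ such that for every $d\ge d_0$ the following are equivalent.
\begin{enumerate}
\item Some stable limit of degree $d$ has singularities of types $p_1,\dots,p_r$ at $r$ distinct points.
\item The integer $d-4$ is prime to each $n_i$.
\end{enumerate}
\end{Theorem}

The degree has to be large, since only finitely many T-singularities occur for a fixed $d$ \cite{Ale}.

\begin{Cor}\label{maincor}
Let $p$ be a Wahl singularity of index $n$. For $d$ sufficiently large, $\Hd$ has a boundary divisor whose general member has a singularity of type $p$ if and only if $\gcd(n,d-4)=1$.
\end{Cor}

The limits constructed for Theorem~\ref{main} are reducible. We do not control their other singularities, and we do not compute $d_0$. In one congruence class a different construction is explicit and gives normal surfaces.

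\begin{Theorem}\label{normal}
Let $d\ge5$, and let $p$ be a Wahl singularity whose index $n$ divides $d-3$.
\begin{enumerate}
\item Some stable limit of degree $d$ has a singularity of type $p$.
\item If $3\mid d$, this limit can be chosen normal, with only T-singularities.
\item If $3\mid d$ and $3\nmid n$, then $\Hd$ has a boundary divisor whose general member is normal and has exactly one non Du Val singularity, of type $p$.
\end{enumerate}
\end{Theorem}

\begin{Cor}\label{count}
If $d\equiv0$ or $6\pmod 9$, then $\Hd$ has at least $\lfloor (d-3)/6\rfloor$ boundary divisors whose general member is normal and has a Wahl singularity as its only non Du Val singularity.
\end{Cor}

In Section~\ref{restrictions} we prove that the congruence condition is necessary, and collect two facts about $\Hd$. Section~\ref{affine} contains the main construction. The complement of a certain surface of degree $n$ in $\PP^3$ is the quotient by $\mu_n$ of the cylinder over a Danielewski surface $x^Jy=z^N-1$. The index one cover of \eqref{T} is a degeneration of another Danielewski surface. We show that all of the relevant cylinders degenerate equivariantly to one another. This is inspired by the theorem of Danielewski and Fieseler that the cylinder does not depend on $J$ \cite{Dan,Fie}; see \cite{MJP} for explicit isomorphisms and \cite{FKZ} for the equivariant setting. By using degenerations in place of isomorphisms we can also change $N$ and the weights of the action. In Section~\ref{proof} we complete these affine families to families of stable surfaces.

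Section~\ref{cubics} proves Theorem~\ref{normal}. It combines the theorem of Urz\'ua and Z\'u\~niga that every Wahl singularity lies on a degeneration of cubic surfaces \cite{UZ} with Mori's degeneration of a hypersurface to a cover of a hypersurface of lower degree \cite{Mori}.

\section{Restrictions on singularities, and boundary divisors}\label{restrictions}

We start with the necessary condition, which holds in every degree.

\begin{Lemma}\label{necessary}
If a stable limit of degree $d$ has a T-singularity of index $n$, then $\gcd(n,d-4)=1$.
\end{Lemma}

\begin{proof}
We may assume that the singularity is \eqref{T}. The surface is the special fiber of a $\QQ$-Gorenstein family over a disk whose other fibers are smooth surfaces of degree $d$. Let $M$ be the Milnor fiber of the singularity in this family. It is the quotient of the simply connected Milnor fiber of $xy=z^{kn}$ by a free action of $\mu_n$, so the torsion subgroup of $H^2(M,\ZZ)$ is the character group $\ZZ/n$. The canonical bundle of the cover has a generator on which $\zeta\in\mu_n$ acts by $\zeta^a$. Hence $c_1(K_M)$ generates the torsion subgroup.

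On the other hand $c_1(K_M)=(d-4)h$, where $h$ is the restriction of the hyperplane class. So $h$ is torsion, and $d-4$ is a unit modulo $n$.
\end{proof}

The next lemma produces divisors without any assumption on obstructions.

\begin{Lemma}\label{divisor}
Let $W$ be a stable limit of degree $d$ with a Wahl singularity $p$. Then $[W]$ lies on a boundary divisor of $\Hd$ whose general member has a singularity of type $p$. If $p$ is the only non Du Val singularity of $W$, the same holds for the general member.
\end{Lemma}

\begin{proof}
Near $[W]$ the moduli space is the quotient of $\Def^{QG}(W)$ by a finite group, and there is a map $\Def^{QG}(W)\to\Def^{QG}(p)=(\CC,0)$ \cite[\S\S3--4]{Hac}. Restrict this function to an irreducible component of the preimage of $\Hd$. It is not identically zero, since smooth surfaces are dense there. Its zero locus therefore has codimension one, and the singularity $p$ persists along it.

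The image of this locus in $\Hd$ contains an analytically open subset of a boundary divisor through $[W]$. Du Val singularities deform to Du Val singularities, so the assertions hold on this open subset. They are constructible conditions, so they hold at a general point of the divisor.
\end{proof}

Let $\OO$ be the local ring of a point on a smooth curve, with fraction field $\KK$. A \emph{stable model} of a pair $(X,C)$ over $\KK$ is a normal projective model $\mathcal X$ of $X$ over $\OO$ such that $(\mathcal X,\mathcal C+\mathcal X_0)$ is log canonical and $K_{\mathcal X}+\mathcal C$ is ample. Here $\mathcal C$ is the closure of $C$ and $\mathcal X_0$ is the special fiber. Stable models are unique and are preserved by finite base change \cite[Chapter 2]{Kol}.

\begin{Lemma}\label{union}
Let $X_1,X_2\subset\PP^3_\KK$ be smooth surfaces meeting transversally, whose degrees add up to $d\ge5$. If $(\mathcal X,\mathcal C)$ is a stable model of $(X_1,X_1\cap X_2)$, then $\mathcal X_0\setminus\mathcal C$ is an open subset of a stable limit of degree $d$.
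\end{Lemma}

\begin{proof}
The surface $X_1\cup X_2$ is stable. It defines a $\KK$-point of $\Hd$, because smooth surfaces are dense among the stable surfaces in $|\mathcal O_{\PP^3}(d)|$. By properness, after a finite base change it extends to a family $\mathcal W$ whose special fiber is a stable limit of degree $d$.

The normalization of $\mathcal W$, with its conductor, is the disjoint union of stable models of the two pairs $(X_i,X_1\cap X_2)$. By uniqueness, the first of them is the base change of $(\mathcal X,\mathcal C)$. The normalization is an isomorphism away from the conductor, which proves the lemma.
\end{proof}

\section{Degenerations of Danielewski surfaces}\label{affine}

In \ref{rules} we set up a notion of equivariant degeneration for affine varieties. In \ref{cylinders} we apply it to cylinders over Danielewski surfaces, and in \ref{creating} we use the result to create T-singularities.

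Throughout, $G=\mu_n$ with $n\ge1$, $\OO=\CC[t]_{(t)}$ and $\KK=\CC(t)$. A \emph{$G$-variety} is a reduced affine scheme of finite type over $\CC$ and of pure dimension, with an action of $G$. It need not be connected. A function or form $f$ is \emph{homogeneous of weight $e\in\ZZ/n$} if $\zeta^*f=\zeta^ef$ for all $\zeta\in G$. We write $\Aff^1(e)$ for the affine line with a coordinate $w$ of weight $e$.

\subsection{Equivariant degenerations}\label{rules}

For $G$-varieties $U$ and $U'$, we write $U\degto U'$ if there is a finitely generated $G$-stable $\OO$-subalgebra $A\subset\KK\otimes\CC[U]$ with
$$A[1/t]=\KK\otimes\CC[U]\qquad\text{and}\qquad A/tA\simeq\CC[U']\ \text{ equivariantly}.$$
We call $A$ a \emph{model}. It is flat over $\OO$, so $\dim U'=\dim U$. The relation $\degto$ is compatible with disjoint unions, with products by $\Aff^1(e)$, and with induction $U\mapsto G\times^{G'}U$ from a subgroup $G'\subset G$.

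\begin{Lemma}\label{cone}
Let $U$ be a smooth $G$-variety and $S\subset U$ a reduced $G$-stable divisor with ideal $I$. If $I/I^2$ is generated by an element of weight $e$, then $U\degto S\times\Aff^1(e)$.
\end{Lemma}

\begin{proof}
This is deformation to the normal cone. For $A=(\OO\otimes\CC[U])[I/t]$ we have $A/tA=\bigoplus_i I^i/I^{i+1}=\CC[S][w]$.
\end{proof}

\begin{Lemma}\label{transitive}
If $U\degto U'\degto U''$ and $U'$ is smooth, then $U\degto U''$.
\end{Lemma}

\begin{proof}
Let $A$ and $B$ be models for the two degenerations, and call the parameter of the first one $\tau$. Choose homogeneous generators $a_i$ of $A$ and $b_j$ of $B$. Since $(\KK\otimes_\CC A)/(\tau)=\KK\otimes\CC[U']=B[1/t]$, we can lift $b_j$ to a homogeneous element $\beta_j\in\KK\otimes_\CC A$, and we can write the image of $a_i$ as $P_i(b)$ for a polynomial $P_i$ over $\KK$. Choose $L$ so that each $t^LP_i$ has coefficients in $t\OO$. Let $R_l$ be finitely many generators of the ideal of relations among the $b_j$ over $\OO$. The elements
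\begin{equation}\label{errors}
t^L\big(a_i-P_i(\beta)\big),\qquad R_l(\beta)
\end{equation}
are divisible by $\tau$. Thus each is $\tau$ times a polynomial in the $t^La_i$ with coefficients in $\KK\otimes_\CC\CC[\tau]_{(\tau)}$.

Now substitute $\tau=t^M$, and let $A'\subset\KK\otimes\CC[U]$ be the $\OO$-algebra generated by the images of the $\beta_j$ and the $t^La_i$. It is $G$-stable and $A'[1/t]=\KK\otimes\CC[U]$. For $M\gg0$ the elements \eqref{errors} lie in $tA'$, and then so do the $t^La_i$. Hence $b_j\mapsto\beta_j$ defines an equivariant surjection $B/tB\to A'/tA'$. So $\Spec(A'/tA')$ is a closed subscheme of $U''$, and by flatness each of its components has dimension $\dim U$. As $U''$ is reduced, it remains to show that this subscheme contains one smooth point of each component of $U''$.

Fix such a point $q$. By Hensel's lemma it lifts to an $\OO$-homomorphism $\sigma:B\to\CC[[t]]$, which gives a $\CC((t))$-point $q'$ of $U'$. The family $\Spec A$ is smooth over the $\tau$-line along $U'$. By the implicit function theorem over $\CC((t))$, its fiber over $\tau=t^M$ has, for $M\gg0$, a point $q_M$ such that $q_M\to q'$ in the $t$-adic topology. Then
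$$\beta_j(q_M)\to\sigma(b_j),\qquad t^La_i(q_M)\to t^LP_i(\sigma(b))\in t\CC[[t]].$$
For $M\gg0$, evaluation at $q_M$ is therefore a homomorphism $A'\to\CC[[t]]$ whose reduction is $q$. Only finitely many points $q$ are needed, so one $M$ works for all of them.
\end{proof}

We use Lemma~\ref{transitive} below without further mention. Every intermediate variety will be smooth.

\subsection{Standard threefolds}\label{cylinders}

Let $N$ be a positive multiple of $n$, let $J\ge1$, and let $u,c$ be units in $\ZZ/n$. The \emph{Danielewski surface}
$$D=D(N,J;u,c)=(x^Jy=z^N-1)\subset\Aff^3$$
is a smooth irreducible $G$-variety, where $x,y,z$ have weights $u,-Ju,c$. The form $dx\wedge dz/x^J$ generates its canonical bundle and has weight $\kappa(D)=c-(J-1)u$. We define the \emph{standard threefold}
$$T(D)=D\times\Aff^1\big(4-\kappa(D)\big).$$
Its canonical bundle has a generator of weight $4$.

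\begin{Lemma}\label{adjunction}
If $T(D)$ contains a closed $G$-stable surface equivariantly isomorphic to a Danielewski surface $D'$, then $T(D)\degto T(D')$.
\end{Lemma}

\begin{proof}
By adjunction the conormal bundle is $\omega_{T(D)}|_{D'}\otimes\omega_{D'}^{-1}$, which has a generator of weight $4-\kappa(D')$. Apply Lemma~\ref{cone}.
\end{proof}

The following embedding is the key step. Note that the weight $b$ is arbitrary.

\begin{Lemma}\label{embedding}
Let $D=D(N,J;u,c)$ and $D'=D(N',J';u,c')$, with $N'\le N$. For every $b\in\ZZ/n$ there is an equivariant closed embedding $D'\hookrightarrow D\times\Aff^1(b)$.
\end{Lemma}

\begin{proof}
Let $R=\CC[D]$ and $R'=\CC[D']$, with generators $x,y,z$ and $x,y',z'$. We regard both as $\CC[x]$-algebras. Since $u$ is a unit, we can choose $m\ge J'$ with $c'-mu\equiv b\pmod n$. Put $\ell=J+m$.

The curve $x=0$ in $D$ consists of $N$ disjoint lines, one for each root of $z^N=1$. The functions $x,y$ are \'etale coordinates along each line, so $R/x^\ell R$ is a product of $N$ copies of $\CC[x,y]/(x^\ell)$. The group $G$ permutes the factors freely, because $c$ is a unit. The same description applies to $R'$. Identify one factor in each orbit for $R'$ with one factor in a corresponding orbit for $R$, and extend equivariantly. Since $x$ has the same weight on both sides and $N'\le N$, we obtain an equivariant isomorphism of $\CC[x]$-algebras
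$$R/x^\ell R\simeq (R'/x^\ell R')\times E,$$
where $E$ is the product of the remaining factors. Let $\theta:R\to R'/x^\ell R'$ be the projection.

Choose $g\in R'$ of weight $c$ lifting $\theta(z)$. Then $g^N-1\equiv x^J\theta(y)$ modulo $x^\ell$. Therefore
$$\psi(z)=g,\qquad \psi(y)=(g^N-1)/x^J$$
defines an equivariant homomorphism of $\CC[x]$-algebras $\psi:R\to R'$, and $\psi\equiv\theta$ modulo $x^m$.

Let $\varepsilon\in E$ be an element of weight $c'$ that equals $1$ on one factor in each orbit. Then $\varepsilon^n=1$. Choose $f\in R$ of weight $c'$ lifting $(z',\varepsilon)$. We have
$$\psi(f)\equiv z'\pmod{x^m},\qquad f^{N'}\equiv1\pmod{x^{J'}}.$$
Extend $\psi$ to $R[w]$ by setting $\psi(w)=(z'-\psi(f))/x^m$. This element has weight $c'-mu\equiv b$, so the extension is equivariant. Since $m\ge J'$, both
$$f+x^mw\qquad\text{and}\qquad \frac{(f+x^mw)^{N'}-1}{x^{J'}}$$
belong to $R[w]$. Their images are $z'$ and $y'$. Thus $\psi:R[w]\to R'$ is surjective.
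\end{proof}

\begin{Prop}\label{flexible}
For any two Danielewski surfaces $D$ and $D'$ for the group $G$, we have $T(D)\degto T(D')$.
\end{Prop}

\begin{proof}
By Lemmas~\ref{embedding} and~\ref{adjunction}, we can keep $u$ fixed, keep or decrease $N$, and change $J$ and $c$ at will. As $J$ varies, $4-\kappa$ takes every value modulo $n$. So we can also give the coordinate $w$ any weight we like, without changing $N$, $u$ or $c$. It remains to increase $N$ and to change $u$.

Give $w$ weight $c$, and let $l\ge1$ satisfy $l\equiv1\pmod n$. The divisor $z=w^l$ is $G$-stable and isomorphic to $D(Nl,J;u,c)$. By Lemma~\ref{adjunction}, we can make $N$ arbitrarily large.

Next let $u'$ be a unit. Give $w$ weight $u'$, and choose $j\ge1$ with $ju'\equiv u$. The divisor $x=w^j$ is $G$-stable and isomorphic to $D(N,Jj;u',c)$. By Lemma~\ref{adjunction}, we can replace $u$ by $u'$.
\end{proof}

\subsection{Creating T-singularities}\label{creating}

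Let $p_1,\dots,p_r$ be as in Theorem~\ref{main}, and let $n\ge2$ be a common multiple of their indices. Put
$$\varphi=x_1^n-x_0^{n-1}x_2,\qquad V=(\varphi=1)\subset\Aff^4,$$
where $x_0,\dots,x_3$ have weight $1$. Then $G$ acts freely on $V$, and
$$V/G=\PP^3\setminus(\varphi=0).$$
The surface $D(n,n-1;1,1)$ has $\kappa\equiv3$, and $V$ is its standard threefold.

\begin{Prop}\label{basket}
Let $e$ be an integer such that $e-4$ is prime to each $n_i$. There is a normal Gorenstein $G$-surface $Z$ such that
\begin{enumerate}
\item $G$ acts freely on $Z$ outside a finite set;
\item $Z/G$ has exactly $r$ singular points, of types $p_1,\dots,p_r$;
\item $V\degto Z\times\Aff^1(e)$.
\end{enumerate}
\end{Prop}

\begin{proof}
By Proposition~\ref{flexible}, $V$ degenerates to a standard threefold of the form $D\times\Aff^1(0)$. Apply Lemma~\ref{cone} to the divisor $w^r=1$. This gives a disjoint union of $r$ standard threefolds, which we treat one at a time.

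Let $G_i=\mu_{n_i}\subset G$. The $i$-th threefold degenerates to a standard threefold of the form $D_i\times\Aff^1(n_i)$. The divisor $w^{n/n_i}=1$ has an invariant equation and is isomorphic to $G\times^{G_i}D_i$. By Lemma~\ref{cone} we reach $G\times^{G_i}(D_i\times\Aff^1(0))$, and $D_i\times\Aff^1(0)$ is a standard threefold for the group $G_i$. We now apply Proposition~\ref{flexible} to $G_i$.

Suppose first that $p_i$ is $\frac1{kn_i^2}(1,kn_ia-1)$. Define units $c$ and $u$ modulo $n_i$ by $c\equiv4-e$ and $ua\equiv c$. We can degenerate to the standard threefold $D(kn_i,1;u,c)\times\Aff^1(e)$. The model generated by $tx$, $t^{kn_i-1}y$ and $tz$ shows that
$$D(kn_i,1;u,c)\degto Z_i=(xy=z^{kn_i}).$$
The weights on $Z_i$ are $u\cdot(1,-1,a)$, so $Z_i/G_i$ has a single singular point, of type $p_i$.

If $p_i$ is Du Val, then $G_i$ is trivial, and the standard threefold with $N=J=1$ is $\Aff^3$. By Lemma~\ref{cone} it degenerates to $Z_i\times\Aff^1$, where $Z_i\subset\Aff^3$ is given by the usual equation of $p_i$.

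The surface $Z=\coprod_i G\times^{G_i}Z_i$ has the required properties.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We cut the family of Proposition~\ref{basket} by a lift of the coordinate $w$, and compactify the result. We then use the standard device of adding a general, sufficiently ample divisor to make it stable.

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{necessary} shows that (1) implies (2). For the converse, there are only finitely many classes modulo $n$. So it is enough to fix $e$ as in Proposition~\ref{basket}, and to prove (1) for all sufficiently large $d\equiv e\pmod n$.

Let $A$ be a model for $V\degto Z\times\Aff^1(e)$. The ring of invariants $A^G$ is finitely generated over $\OO$, and $A^G[1/t]$ is the coordinate ring of $\PP^3_\KK\setminus(\varphi=0)$. Choose generators
$$g_0/\varphi^\delta,\dots,g_\nu/\varphi^\delta$$
of $A^G$, where $\delta\ge1$, the $g_i$ are forms of degree $n\delta$ over $\KK$, and $g_0=\varphi^\delta$. By adding monomials multiplied by high powers of $t$, we may assume that the $g_i$ span all forms of degree $n\delta$. The integer $\delta$ is now fixed. Put $d_1=d-7n\delta$.

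\smallskip
\noindent\textbf{Step 1. An affine family.}
Let $F\in A$ be an element of weight $e$ that reduces to $w$. It is a polynomial in $x_0,\dots,x_3$ over $\KK$, whose monomials we may take to have degrees congruent to $e$ modulo $n$. For $d$ large, we multiply these monomials by powers of $\varphi$ and so represent $F$ by a form of degree $d_1$.

For $M\gg0$ we have $t^M\Phi\in tA$ for every complex form $\Phi$ of degree $d_1$. Replace $F$ by $F+t^M\Phi$ with $\Phi$ general. Then $F$ still reduces to $w$, and the surface $X_1=(F=0)\subset\PP^3_\KK$ is smooth, because $\CC$ is Zariski dense in $\KK$.

Since $w$ is not a zero divisor in $A/tA$, the ring $A/FA$ is flat over $\OO$, with special fiber $Z$. Let
$$\mathcal U=\Spec\,(A/FA)^G .$$
This is a flat family with generic fiber $X_1\setminus(\varphi=0)$ and special fiber $\mathcal U_0=Z/G$. It is the quotient of a normal Gorenstein scheme by an action that is free in codimension one, so $K_{\mathcal U}$ is $\QQ$-Cartier. By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(\mathcal U,\mathcal U_0)$ is purely log terminal. As $\mathcal U_0$ is Cartier and the generic fiber is smooth, $\mathcal U$ has canonical singularities. The same argument applies after any finite base change.

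\smallskip
\noindent\textbf{Step 2. A projective family.}
The forms $g_i$ embed $X_1$ in $\PP^\nu_\KK$. Let $\mathcal P$ be its closure in $\PP^\nu_\OO$. The coordinate ring of the chart $g_0\ne0$ of $\mathcal P$ is the image of $A^G$ in $(A/FA)[1/t]$. So this chart is $\mathcal U$.

After a finite base change, take a semistable resolution of $\mathcal P$ that is an isomorphism on the generic fiber. Let $\rho:\mathcal X\to\mathcal P$ be its relative canonical model over $\mathcal P$ \cite[Chapter 7]{KM}. Then $\mathcal X$ is canonical, $(\mathcal X,\mathcal X_0)$ is log canonical, and $K_{\mathcal X}$ is $\rho$-ample. The map $\rho$ is an isomorphism on the generic fiber. It is also an isomorphism over $\mathcal U$, because $\mathcal U$ is already canonical. In particular, $\mathcal X_0$ has singular points of types $p_1,\dots,p_r$.

Let $L=\rho^*\mathcal O(1)$. We claim that $K_{\mathcal X}+7L$ is ample. By the cone theorem and Kawamata's bound on lengths \cite{Kaw}, each $K_{\mathcal X}$-negative extremal ray over the base is spanned by a curve $C$ with $-K_{\mathcal X}\cdot C\le6$. Such a curve is not contracted by $\rho$, so $L\cdot C\ge1$. Since $L$ is nef, it follows that $K_{\mathcal X}+6L$ is nef. Moreover $K_{\mathcal X}+mL$ is ample for $m\gg0$. The claim follows by taking a convex combination.

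\smallskip
\noindent\textbf{Step 3. The stable limit.}
Let $X_2\subset\PP^3_\KK$ be defined by a general complex linear combination of the monomials of degree $7$ in the $g_i$. These monomials span all forms of degree $7n\delta$ over $\KK$, so $X_2$ is smooth and transversal to $X_1$. They also define a base point free subsystem of $|7L|$. Its general member $\mathcal C$ contains no component of $\mathcal X_0$, and so is the closure of $X_1\cap X_2$. It avoids the points $p_i$, and by Bertini's theorem $(\mathcal X,\mathcal C+\mathcal X_0)$ is log canonical.

Thus $(\mathcal X,\mathcal C)$ is a stable model of $(X_1,X_1\cap X_2)$. The degrees of $X_1$ and $X_2$ add up to $d$, and Lemma~\ref{union} completes the proof.
\end{proof}

Corollary~\ref{maincor} follows from Theorem~\ref{main} and Lemma~\ref{divisor}.

\section{Normal stable limits}\label{cubics}

In \ref{dP} we degenerate cubic surfaces, and in \ref{covers} we take covers of the limit to prove Theorem~\ref{normal}.

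\subsection{Degenerations of cubic surfaces}\label{dP}

The next lemma is essentially due to Urz\'ua and Z\'u\~niga \cite{UZ}. We give a short proof, based on their canonical markings, because we need the curve $\Gamma$ and the ampleness of $-K_S$.

\begin{Lemma}\label{delPezzo}
Let $p$ be a Wahl singularity. There is a normal projective surface $S$ with $-K_S$ ample and $K_S^2=3$, whose only non Du Val singularity is $p$, and such that $|-K_S|$ contains an integral curve $\Gamma$.
\end{Lemma}

\begin{proof}
Let $[b_1,\dots,b_s]$ be the chain of negative self-intersections in the minimal resolution of $p$. By \cite{Wahl,KSB}, it is obtained from $[4]$ by repeatedly applying the operations
\begin{equation}\label{ops}
[e_1,\dots,e_i]\mapsto[2,e_1,\dots,e_i+1],\qquad [e_1,\dots,e_i]\mapsto[e_1+1,\dots,e_i,2].
\end{equation}
In particular $\sum b_i=3s+1$. Contracting the chain raises $K^2$ by $s$.

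Start with the anticanonical cycle in $\PP^2$ formed by a smooth conic $Q$ and a transversal line $\Lambda$. A cycle stays anticanonical if we blow up a smooth point and take the proper transform, or blow up a node and take the reduced total transform. If $s=1$, blow up five general points of $\Lambda$.

If $s\ge2$, we may assume by symmetry that the chain comes from $[5,2]$ by a sequence of operations \eqref{ops}. Apply the same sequence to $[1,1]$, and call the result $[e_1,\dots,e_s]$. Then $e_i\le b_i$ for all $i$. Both operations send $[1,1]$ to its blowup $[2,1,2]$, and both commute with blowing up a node of the chain. By induction, $[e_1,\dots,e_s]$ is obtained from $[1,1]$ by blowing up nodes. Now blow up a general point of $\Lambda$ and one point of $Q\cap\Lambda$. The cycle consists of $Q$, with $Q^2=3$, and a chain $[1,1]$. Blow up nodes of this chain to obtain $[e_1,\dots,e_s]$, and then smooth points to obtain $[b_1,\dots,b_s]$.

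In either case, blow up general points of $Q$ until $Q^2=2$. Let $B$ be the sum of the curves in the chain. Then $B^2=-s-3$ and $Q\cdot B=2$, so $K^2=(Q+B)^2=3-s$. Contract $B$. On the resulting surface the image $\Gamma$ of $Q$ is an integral anticanonical curve with $\Gamma^2=3$, so $-K$ is nef and big. The curves of degree zero are disjoint from $\Gamma$, which passes through $p$. Hence they are $(-2)$-curves in the smooth locus, and contracting them gives $S$.
\end{proof}

Since $-K_S$ is big, there are no local-to-global obstructions to deformations of $S$ \cite[Proposition 3.1]{HP}. So $S$ has a $\QQ$-Gorenstein smoothing $\mathcal S$ over a smooth curve, whose general fiber is a smooth cubic surface. Put $H=-K_S$ and
$$R=\bigoplus_{i\ge0}R_i,\qquad R_i=H^0(S,iH).$$
Kawamata--Viehweg vanishing gives $H^1(S,iH)=H^2(S,iH)=0$ for $i\ge0$. Hence $R$ is the special fiber of the relative anticanonical ring of $\mathcal S$, and it has the Hilbert function of a cubic surface.

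\begin{Lemma}\label{free}
For $m\ge1$, the base locus of $|mH|$ is a finite subset of $\Gamma$. It is empty if the index $n$ of $p$ divides $m$.
\end{Lemma}

\begin{proof}
The system contains $m\Gamma$, and $\Gamma$ is not a fixed component because $\dim R_m>\dim R_{m-1}$. Suppose that $n\mid m$, so that $mH$ is Cartier. The curve $\Gamma$ has arithmetic genus $h^2(S,K_S)=1$. The line bundle $mH|_\Gamma$ has degree $3m\ge2$, so it is globally generated. Its sections lift to $S$, since $H^1(S,(m-1)H)=0$.
\end{proof}

\subsection{Covers}\label{covers}

\begin{proof}[Proof of Theorem~\ref{normal}]
By Lemma~\ref{free}, a general member of $|(d-3)H|$ is a smooth curve that avoids the singular points of $S$. Lift it to a divisor $\mathcal C$ on $\mathcal S$. On the generic fiber $X_1\subset\PP^3$, this divisor is cut out by a surface $X_2$ of degree $d-3$. After adding to its equation a general form times a high power of the parameter, $X_2$ is smooth and transversal to $X_1$. The pair $(\mathcal S,\mathcal C+S)$ is log canonical by inversion of adjunction, and $K_{\mathcal S}+\mathcal C\sim-(d-4)K_{\mathcal S}$ is ample. Lemma~\ref{union} gives (1).

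Now let $d=3l$, so that $l\ge2$. Let $w$ be a variable of degree $3$, choose general elements $g\in R_{d-3}$ and $g'\in R_d$, and put
$$W=(w^l+gw+g'=0)\subset\Proj R[w].$$
This surface avoids the vertex of the cone $\Proj R[w]$, and it is a finite cover of $S$ of degree $l$. We determine its singularities.

Over the smooth locus of $S$, Bertini's theorem shows that $W$ is smooth, except possibly at points with $w=0$ over the base locus of $|dH|$. By Lemma~\ref{free}, $g$ does not vanish on that finite set. So the derivative of the equation with respect to $w$ is nonzero at these points, and $W$ is smooth there too.

Let $q$ be a singular point of $S$, and trivialize $H$ on the index one cover at $q$. Since $g(q)\ne0$ and $g$ may be rescaled, the polynomial $w^l+g(q)w+g'(q)$ has simple roots. If $q$ is Du Val, then $W\to S$ is \'etale over $q$, and $W$ has Du Val singularities there.

If $q=p$, then over a neighborhood of $p$ the surface $W$ is the quotient by $\mu_n$ of $l$ disjoint copies of the germ $(xy=z^n)$, one for each root. Here $w$ has weight $3h$, where $h$ is a unit modulo $n$, and $g'$ has weight $dh\equiv 3h$. A root fixed by $\mu_n$ gives a singularity of type $p$. If $n=3$, every root is fixed. If $n\ne3$, then $g'(p)=0$, and the root $w=0$ is fixed. The other roots have stabilizer $\mu_{\gcd(3,n)}$. They give T-singularities of index $3$ if $3\mid n$, and $A_{n-1}$ singularities if $3\nmid n$.

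Thus $W$ is normal with only T-singularities, one of which has type $p$. If $3\nmid n$, all the others are Du Val. By adjunction $K_W$ is the pullback of $K_S+3(l-1)H=(d-4)H$, so it is ample.

It remains to see that $[W]\in\Hd$. Lift $g$ and $g'$ to $\mathcal S$. This gives a deformation of $W$ which is locally induced by an equivariant deformation of the index one cover, and so is $\QQ$-Gorenstein. Its general fiber is a stable surface of the form
$$\big(f_3=0,\ \ w^l+g_{d-3}w+g_d=0\big)\subset\PP(1,1,1,1,3),$$
where $f_3$, $g_{d-3}$ and $g_d$ are forms in $x_0,\dots,x_3$ of the indicated degrees. In particular $W$ is connected. Deform the first equation to $f_3=\tau w$. For small $\tau\ne0$ we can eliminate $w$, and we obtain a stable surface of degree $d$ in $\PP^3$. Since $\Hd$ is closed, it contains $[W]$. This proves (2), and (3) follows from Lemma~\ref{divisor}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{count}]
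The integer $m=(d-3)/3$ is prime to $3$. The singularity $\frac1{n^2}(1,na-1)$, with $0<a<n$, determines the fraction $a/n$ up to replacing it by $1-a/n$. So the fractions $i/m$ with $1\le i\le m/2$ give $\lfloor m/2\rfloor$ different Wahl singularities whose indices divide $m$. The divisors attached to them by Theorem~\ref{normal}(3) are distinct.
\end{proof}

\end{document}
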